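\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm,esint,hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[Definition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bRic}{\mathbf{Ric}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\Li}{L^{\infty-}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
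\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}

\title{Synthetic and distributional lower Ricci curvature bounds\\ for metrics without derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a continuous weighted Riemannian metric on a closed manifold satisfies the curvature-dimension condition if and only if its Ricci tensor, computed in harmonic coordinates, is bounded below in the sense of distributions. Neither a weak derivative nor a modulus of continuity is assumed. The equivalence also holds in every oriented orthonormal coframe with square integrable exterior derivative, and in this form it extends to a class of discontinuous metrics. For general bounded metrics it is false.
\end{abstract}

\section{Introduction}

There are two established ways of saying that a metric which is not twice differentiable has Ricci curvature at least $K$. One may view the manifold as a metric measure space and impose the condition $\CD(K,N)$ of Lott--Villani and Sturm (\cite{LV09,Sturm}). Or one may compute the Ricci tensor as a Schwartz distribution and require an inequality between distributions. The first approach applies to every continuous metric. The second is usually confined to metrics with square integrable Christoffel symbols (\cite{GT87,LM07}).

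Kunzinger, Oberguggenberger and Vickers \cite{KOV} compared the two on closed manifolds. They showed that the distributional bound implies the synthetic one for $C^1$-metrics, and proved the converse for $C^{1,1}$-metrics whose regularisations satisfy a convergence condition. They asked whether the theories branch when the regularity is lowered further. Mondino and Ryborz \cite{MR} obtained the equivalence for metrics and weights in $C^0\cap W^{1,2}_\loc$, also on non-compact manifolds under a volume growth condition. The first implication for Lipschitz metrics was found independently in \cite{KOhV}. These results assume a full derivative of the metric, which the synthetic condition does not provide: there is a convex $C^1$-surface whose metric is not of class $W^{1,2}$ in any Lipschitz coordinates (Example \ref{ex:convex}).

We remove this assumption on closed manifolds. Our main result, Theorem \ref{th:main}, has two parts. First, for \emph{every} continuous metric and weight, $\CD(K,N)$ holds if and only if the $N$-Ricci tensor is bounded below by $K$ as a distribution in harmonic coordinates. Second, curvature can also be computed from Cartan's equations in any bounded, oriented orthonormal coframe $\theta$ with $d\theta\in L^2$, which again does not require the metric to have a derivative. The resulting bound is equivalent to the synthetic one if the metric is continuous, and also if it is discontinuous but $\theta$ has uniformly positive symmetric part. The latter case includes the Geroch--Traschen class $L^\infty\cap W^{1,2}$. It is natural to hope for the same statement for all bounded metrics, but this is false (Example \ref{ex:branch}). So the theories do not branch for continuous metrics, and they do branch for bounded ones.

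The main difficulty is that a distributional bound controls only regular vector fields, whereas the synthetic condition amounts to Bochner's inequality for all solutions of the Poisson equation. Harmonic charts of a continuous metric need not be bi-Lipschitz, but solutions turn out to be of class $C^{1,\alpha}$ in them, and a commutator estimate of the type used in \cite{DL89,CET94} then applies. The comparison of solutions with harmonic coordinates follows an idea of Avellaneda and Lin \cite{AL87}. Renormalising a harmonic map linearly at each scale is familiar from \cite{CJN21,BNS22}, where a curvature bound is assumed. For elliptic theory in bi-Lipschitz charts of RCD spaces see \cite{HZ26}. In a coframe we replace the Laplacian by a $p$-Laplacian with $p$ close to $1$. This keeps the flux almost bounded at the cost of a logarithm, which we recover by truncating the connection at well chosen levels.

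Sections \ref{sec:synth} and \ref{sec:dist} describe the synthetic and the distributional setting. Section \ref{sec:reg} contains the regularisation results, and Sections \ref{sec:d2s} and \ref{sec:s2d} prove the two implications.

\section{Fundamentals of the synthetic theory for bounded metrics}\label{sec:synth}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge2$, $K\in\R$ and $N\in[n,\infty]$. We fix a smooth metric $h$ of volume one, and $|S|$ and $\|\cdot\|_p$ refer to $\vol_h$. A \emph{bounded metric} is a measurable Riemannian metric $g$ with $C^{-1}h\le g\le Ch$. Given $V\in L^\infty(M)$, put
\[
\m=e^{-V}\vol_g,\qquad \cE(f)=\int|\nabla f|^2\,d\m,\qquad
d_g(x,y)=\sup\{f(x)-f(y): f \text{ Lipschitz},\ |\nabla f|\le1\text{ a.e.}\}.
\]
For continuous $g$ this is the usual distance. We write $\dv$ for the weak divergence with respect to $\m$, $\Delta=\dv\nabla$, and $P_t$ for the heat semigroup. If $N=n$, the quotient $a^2/(N-n)$ means $0$ for $a=0$ and $\infty$ otherwise. Then
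\begin{equation}\label{eq:elem}
\frac{a^2}{n}+\frac{(a-b)^2}{N-n}\ge\frac{b^2}{N}\qquad(a,b\in\R).
\end{equation}

\begin{Definition}
The pair $(g,V)$ satisfies the \emph{synthetic bound} if $(M,d_g,\m)$ is a $\CD(K,N)$ space whose Cheeger energy is $\frac12\cE$.
\end{Definition}

The second requirement says that $g$ can be recovered from $d_g$. It may fail for discontinuous metrics, even in the Geroch--Traschen class (\cite{Ryb}).

\begin{Proposition}\label{prop:BE}
If $g$ is continuous, the Cheeger energy is $\frac12\cE$, so the synthetic bound is just $\CD(K,N)$. In general, the synthetic bound is equivalent to
\begin{equation}\label{eq:BE}
\frac12\int|\nabla v|^2\Delta\phi\,d\m\ge\int\phi\Big(\la\nabla v,\nabla\Delta v\ra+K|\nabla v|^2+\frac{(\Delta v)^2}{N}\Big)d\m
\end{equation}
for all $v,\phi\in\Dom(\Delta)$ with $\Delta v\in W^{1,2}$, $\phi\ge0$ and $\phi,\Delta\phi\in L^\infty$.
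\end{Proposition}
\begin{proof}
The distance $d_g$ is bi-Lipschitz equivalent to $d_h$, and functions with bounded gradient are Lipschitz. By \cite[Th.\ 3.14]{AGS15}, the Cheeger energy is $\frac12\cE$ provided that for each smooth $f$ there are Lipschitz $f_j\to f$ in $L^2$ and continuous $G_j\ge|\nabla f_j|$ with $\limsup\int G_j^2\,d\m\le\cE(f)$. If $g$ is continuous, take $f_j=f$ and $G_j=|\nabla f|$. If \eqref{eq:BE} holds, then $|\nabla P_tf|^2\le e^{-2Kt}P_t|\nabla f|^2$. The right-hand side is continuous by the De Giorgi--Nash theorem, so $f_j=P_{1/j}f$ will do. Once the energies agree, the claim is the known equivalence of \eqref{eq:BE} and $\mathrm{RCD}(K,N)$, see \cite{AGS14,AGS15} for $N=\infty$ and \cite{EKS15,AMS19,CM21} for $N<\infty$.
\end{proof}

Both sides of \eqref{eq:BE} are continuous in $\|v\|_{W^{1,2}}+\|\Delta v\|_{W^{1,2}}$. It therefore suffices to check it for
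\begin{equation}\label{eq:res}
v=(b-\Delta)^{-1}f,\qquad f\in C^\infty(M),\quad b:=|K|+1.
\end{equation}

Whenever vector fields $X,Y$ have a divergence and a covariant derivative in $L^2$, we put
\[
\cR(X,Y):=\int\big(\dv X\dv Y-\tr(\nabla X\circ\nabla Y)\big)d\m,\qquad
Q(X):=K|X|^2+\frac{(\tr\nabla X-\dv X)^2}{N-n}.
\]
The Leibniz rule gives
\begin{equation}\label{eq:Rphi}
\cR(X,\phi X)=\int\Big(\phi\big((\dv X)^2-\tr(\nabla X\circ\nabla X)\big)+(X\phi)\dv X-(\nabla_XX)\phi\Big)d\m,
\end{equation}
as well as $\cR(\psi X,\psi X)=\cR(X,\psi^2X)$ and $Q(\psi X)=\psi^2Q(X)$. For smooth $g$ and $V$, Bochner's formula shows that \eqref{eq:Rphi} equals $\int\phi\,(\Ric+\nabla^2V)(X,X)\,d\m$. Since $\tr\nabla X-\dv X=XV$, the classical bound $\Ric_N\ge K$ takes the form
\begin{equation}\label{eq:loc}
\cR(X,\phi X)\ge\int\phi\,Q(X)\,d\m\qquad(\phi\ge0).
\end{equation}
Taking $\psi=\sqrt{\phi+\eps}$ and letting $\eps\to0$, we see that \eqref{eq:loc} follows from its special case $\phi=1$, applied to the fields $\psi X$.

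We shall use the following part of Gigli's calculus (\cite[Sec.\ 3.4--3.6]{Gig18}), with the dimensional term due to Han (\cite[Sec.\ 3, 4]{Han18}). There the space $\cH$ is denoted by $H^{1,2}_H(TM)$.

\begin{Theorem}\label{th:gigli}
Assume the synthetic bound. There is a space $\cH$ of vector fields, complete for the norm $(\|X\|_2^2+\|dX^\flat\|_2^2+\|\dv X\|_2^2)^{1/2}$, which contains $\nabla f$ for all $f\in\Dom(\Delta)$ and is stable under multiplication by Lipschitz functions. It carries a covariant derivative $\nabla:\cH\to L^2$ which obeys the Leibniz rule and
\begin{equation}\label{eq:LC}
d\la X,Y\ra=\la\nabla X,Y\ra+\la X,\nabla Y\ra,\qquad dX^\flat(Y,Z)=\la\nabla_YX,Z\ra-\la\nabla_ZX,Y\ra.
\end{equation}
Moreover, $\cR(X,X)\ge\int Q(X)\,d\m$ for all $X\in\cH$.
\end{Theorem}

In particular, \eqref{eq:loc} holds for $X\in\cH$ and Lipschitz $\phi\ge0$. Also, $\phi\nabla v\in\cH$ if $\phi$ is Lipschitz and $v$ is harmonic near its support. Indeed, composing $P_t\psi$ with a smooth real function, for suitable $\psi$ and small $t$, gives a Lipschitz cut-off $\zeta$ with bounded Laplacian, and $\zeta v\in\Dom(\Delta)$.

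\section{Distributional curvature quantities}\label{sec:dist}

\subsection{Harmonic charts}
Let $g$ and $V$ be continuous, and write $\Li:=\bigcap_{p<\infty}L^p_\loc$. A \emph{harmonic chart} is a homeomorphism $u$ from an open subset of $M$ onto an open subset of $\R^n$ such that $\Delta u^i=0$ and $u,u^{-1}\in W^{1,p}_\loc$ for all $p<\infty$. Such charts cover $M$ (Proposition \ref{prop:charts}). The chain rule and the change of variables formula hold for $u^{\pm1}$. By H\"older's inequality, these maps preserve $L^q_\loc$ and $W^{1,q}_\loc$, $1<q<\infty$, up to an arbitrarily small loss in $q$.

In the coordinates $y=u(x)$ write $g^{ij}=\la\nabla u^i,\nabla u^j\ra$ and $d\m=\mu\,dy$. Then $g^{ij},g_{ij},\mu^{\pm1}\in\Li$, and
\begin{equation}\label{eq:divfree}
\partial_i(\mu g^{ij})=0,\qquad\Delta F=g^{ij}\partial_i\partial_jF\quad\text{for smooth }F.
\end{equation}
If $g^{ij}\in W^{1,1}_\loc$, the Hessian $H^k=-\Gamma^k_{ij}\,dy^i\otimes dy^j$ of $u^k$ is given a.e.\ by
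\begin{equation}\label{eq:koszul}
2H^k(\nabla u^i,\nabla u^j)=g^{il}\partial_lg^{jk}+g^{jl}\partial_lg^{ik}-g^{kl}\partial_lg^{ij}.
\end{equation}
For smooth data one has $(\Ric+\nabla^2V)^{ij}=\frac12\Delta g^{ij}-\la H^i,H^j\ra$ (cf.\ \cite{DK81}) and $\tr H^i=\la\nabla V,\nabla u^i\ra$. This leads to the following definition.

\begin{Definition}\label{def:harm}
The Ricci tensor is \emph{defined} in a harmonic chart if $g^{ij}\in W^{1,1}_\loc$ and $|H^k|\in L^2_\loc(\m)$. Its density is then the distribution
\[
\bRic^{ij}:=\tfrac12\partial_k(\mu g^{kl}\partial_lg^{ij})-\mu\la H^i,H^j\ra.
\]
We say that $\Ric_N\ge K$ in the chart if the Ricci tensor is defined and, for all $\xi\in\R^n$,
\[
\xi_i\xi_j\bRic^{ij}\ge\mu\Big(Kg^{ij}\xi_i\xi_j+\frac{(\xi_i\tr H^i)^2}{N-n}\Big)\quad\text{in }\mathcal D'.
\]
\end{Definition}

To see that $\bRic^{ij}$ is a distribution, note that $\partial_lg^{ij}=H^i_{lp}g^{pj}+H^j_{lp}g^{pi}$ lies in $L^q_\loc$ for all $q<2$. It follows that $g_{ij}\in W^{1,q}_\loc$ as well, by inverting $g^{ij}+\eps\delta^{ij}$ and letting $\eps\to0$. By \eqref{eq:divfree}, $\partial_k\mu=\partial_i(\mu g^{ij}g_{jk})=\mu g^{ij}\partial_ig_{jk}$. Thus
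\begin{equation}\label{eq:sob}
g^{ij},\ g_{ij},\ \mu,\ \mu g^{ij}\in W^{1,q}_\loc\cap\Li\qquad(q<2).
\end{equation}
If $V$ is constant, \eqref{eq:koszul} gives $\mu\tr H^k=\partial_l(\mu g^{lk})=0$, and the bound does not depend on $N$.

\subsection{Coframes}
Now let $g$ be a bounded metric and $V\in W^{1,2}\cap L^\infty$. Let $E\to M$ be a smooth Euclidean vector bundle of rank $n$ with a smooth metric connection $D$.

\begin{Definition}
An \emph{admissible coframe} is a measurable fibrewise isometry $\theta:(TM,g)\to E$ such that $d^D\theta\in L^2$ and $\det\theta$ has a.e.\ constant sign in each connected local trivialisation. It is \emph{accretive} if $E=(TM,h)$ and $h(\theta v,v)\ge c\,h(v,v)$ a.e.\ for some $c>0$.
\end{Definition}

Locally, $\theta$ is an orthonormal coframe $(\theta^a)$ with $d\theta^a\in L^2$; we denote the dual frame by $(e_a)$. For related structures with $d\theta^a\in L^\infty$ see \cite{HS02}. Cartan's equation $d^D\theta+\omega\wedge\theta=0$ determines an $\mathfrak{so}(E)$-valued one-form $\omega\in L^2$ algebraically. Put
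\[
\cW:=\{X:\theta X\in W^{1,2}\cap L^\infty\},\qquad\nabla X:=\theta^{-1}(D+\omega)\theta X.
\]
Mollification shows that bounded forms with exterior derivative in $L^2$ obey the Leibniz rule. Hence \eqref{eq:LC} holds on $\cW$, and $\dv X=\tr\nabla X-XV$. So $\phi\mapsto\cR(X,\phi X)$ is a distribution, which represents $(\Ric+\nabla^2V)(X,X)\,\m$.

\begin{Definition}\label{def:frame}
We say that $\Ric_N\ge K$ in the coframe $\theta$ if \eqref{eq:loc} holds whenever $\theta X$ and $\phi\ge0$ are smooth.
\end{Definition}

By mollifying $\theta X$ and using the observation after \eqref{eq:loc}, we see that \eqref{eq:loc} then holds for all $X\in\cW$ and $0\le\phi\in W^{1,2}\cap L^\infty$.

\begin{remark}\label{rem:GT}
If $g\in W^{1,2}$, then $\theta=(h^{-1}g)^{1/2}$ is admissible and accretive, and Definition \ref{def:frame} is the usual one of \cite{KOV,MR}. Indeed, the usual components $\Ric_{ij}+\nabla^2_{ij}V$ lie locally in $W^{-1,2}+L^1$. Their pairing with $\phi X^iX^je^{-V}\sqrt{\det g}$ equals $\cR(X,\phi X)$, since this is true for smooth data and both sides pass to the limit under mollification. By mollification again, positivity on smooth test objects is equivalent to positivity on those in $W^{1,2}\cap L^\infty$.
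\end{remark}

We need the fact that $\cR(X,X)$ is only of first degree in the derivative of $\sigma:=\theta X$. Let $\varpi:=(1,d^D\theta,dV)$. Then
\begin{equation}\label{eq:I}
\cR(X,X)=\int I(\theta,V,\sigma)\,d\vol_h,\qquad I=B_1(\varpi,\sigma,D\sigma)+B_2(\varpi,\varpi,\sigma,\sigma),
\end{equation}
where the multilinear forms $B_1,B_2$ depend smoothly on $x$, $V(x)$ and the invertible map $\theta(x)$. To see this, take a partition of unity $(\zeta_j)$ subordinate to local trivialisations. The only terms not of the stated form are
\[
\int\zeta_j\big(e_a\sigma^a\,e_b\sigma^b-e_b\sigma^a\,e_a\sigma^b\big)d\m=\pm\int\zeta_j\,d\sigma^a\wedge d\sigma^b\wedge\Theta_{ab}=\pm\int\sigma^a\,d\sigma^b\wedge d(\zeta_j\Theta_{ab}),
\]
where $\Theta_{ab}=e^{-V}\iota_{e_b}\iota_{e_a}(\theta^1\wedge\dots\wedge\theta^n)$. Up to sign, $\Theta_{ab}$ is $e^{-V}$ times a product of the $\theta^c$, so $d(\zeta_j\Theta_{ab})$ is linear in $\varpi$.

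Finally, we recall the Poincar\'e lemma of \cite{IL93}. On a ball of radius $r$ in $\R^n$, a one-form $\alpha$ with $\alpha,d\alpha\in L^p$, $1<p<\infty$, can be written as
\begin{equation}\label{eq:IL}
\alpha=dF+\alpha',\qquad r^{-1}\|\alpha'\|_{L^p}+\|\partial\alpha'\|_{L^p}\le C\|d\alpha\|_{L^p}.
\end{equation}

\section{Regularisation in harmonic charts and in coframes}\label{sec:reg}

We fix a mollifier $\rho\ge0$ supported in the unit ball and put $\rho_s=s^{-n}\rho(\cdot/s)$.

\begin{Proposition}\label{prop:charts}
Let $g$ and $V$ be continuous.
\begin{itemize}
\item[(i)] Every point of $M$ lies in a harmonic chart.
\item[(ii)] If $f\in W^{1,2}_\loc$ and $\Delta f\in\Li$, then $f$ is of class $C^{1,\alpha}_\loc$ in every harmonic chart, for all $\alpha<1$.
\end{itemize}
\end{Proposition}
\begin{proof}
We work in a smooth chart. There $\Delta w$ is a positive continuous multiple of $\partial\cdot(a\,\partial w)$, where $a$ is continuous and positive definite. Let $\osc(s)$ be the modulus of continuity of $a$, and put $\|w\|_{x,s}=(\fint_{B_s(x)}|w|^2)^{1/2}$. Compare $w$ on $B_s(x)$ with the solution $\bar w$ of $\partial\cdot(a(x)\partial\bar w)=0$ that has the same boundary values, and let $\xi=\partial\bar w(x)$. The energy estimate for $w-\bar w$ and interior estimates for $\bar w$ give $|\xi|\le C\|\partial w\|_{x,s}$ and
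\begin{equation}\label{eq:freeze}
\|\partial w-\xi\|_{x,\tau s}\le C\tau\|\partial w-\xi_0\|_{x,s}+C\tau^{-n/2}\big(\osc(s)\|\partial w\|_{x,s}+s\|\Delta w\|_{x,s}\big)
\end{equation}
for all $\tau\le\frac12$ and all constants $\xi_0$.

(i) Let $u$ be harmonic on $B_{2r}(x_0)$ with $u(x)=x$ on the boundary. Then $\|\partial u-I\|_{x_0,2r}\le C\osc(2r)$. For $x\in B_r(x_0)$ and $s\le r$ let $A_{x,s}$ be the mean of $\partial u$ over $B_s(x)$. If it is invertible, put $\eps(x,s)=\|A_{x,s}^{-1}\partial u-I\|_{x,s}$. Clearly
\begin{equation}\label{eq:nest}
|A_{x,s}^{-1}A_{x,\tau s}-I|\le\tau^{-n/2}\eps(x,s)\qquad(0<\tau\le1).
\end{equation}
If the right-hand side is at most $\frac12$ and $\tau\le\frac12$, then \eqref{eq:freeze} for $w=A_{x,s}^{-1}u$ and $\xi_0=I$ yields
\[
\eps(x,\tau s)\le C\tau\,\eps(x,s)+C\tau^{-n/2}\osc(s).
\]
Fix $\tau$ with $C\tau\le\frac12$, take $r$ small, and iterate from $\eps(x,r)\le C\osc(2r)$. Using \eqref{eq:nest} for the intermediate radii, we find that $\det A_{x,s}>0$, that $\eps(x,s)$ is as small as we please, and that $\eps(x,s)\to0$ uniformly as $s\to0$. By \eqref{eq:nest} again,
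\begin{equation}\label{eq:growth}
|A_{x,s}^{\pm1}|\le C_\beta s^{-\beta}\qquad\text{for every }\beta>0.
\end{equation}

The map $w(z)=A_{x,s}^{-1}u(z)-z$ solves $\partial\cdot(a\,\partial w)=-\partial\cdot(a-a(x))$. By De Giorgi's estimate, its oscillation on $\bar B_{s/2}(x)$ is at most $Cs(\eps(x,s)+\osc(s))\le s/4$. Taking $s=2|z-x|$ shows that $u(z)\ne u(x)$. So $u$ is injective on $B_{r/4}(x_0)$, hence a homeomorphism onto an open set.

By Chebyshev's inequality, $|A_{x,s}^{-1}\partial u-I|\le C\eps(x,s)$ on three quarters of the cube inscribed in $B_s(x)$. Lebesgue's density theorem now gives $\det\partial u>0$ a.e. Moreover, each of the functions $\log|(\partial u)^{\pm1}|$ is within $C\eps(x,s)$ of a constant on that part of the cube. The John--Str\"omberg theorem \cite{Str79} states that a function which is within $t$ of a constant on three quarters of every subcube of a cube has BMO norm at most $Ct$ there. So our two functions have arbitrarily small BMO norm on small cubes, and $(\partial u)^{\pm1}\in\Li$ by the John--Nirenberg inequality. The inverse of a $W^{1,n}_\loc$-homeomorphism with a.e.\ positive Jacobian lies in $W^{1,1}_\loc$ (\cite[Ch.\ 5]{HK14}). Its derivative is $(\partial u)^{-1}\circ u^{-1}$, which belongs to $\Li$ by a change of variables.

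(ii) First consider a chart $u$ constructed as above. Let $e(x,s)$ be the minimum of $\|\partial f-c\,\partial u\|_{x,s}$ over row vectors $c$, attained at $c_{x,s}$. Apply \eqref{eq:freeze} to $w=f-c_{x,s}u$ with $\xi_0=0$. Replacing $\xi$ by $\xi A_{x,s}^{-1}\partial u$, we obtain for every $p<\infty$
\[
e(x,\tau s)\le C\big(\tau+\tau^{-n/2}(\osc(s)+\eps(x,s))\big)e(x,s)+C_{\tau,p}\,s^{1-n/p}.
\]
Iteration with small $\tau$ gives $e(x,s)\le C_\alpha s^\alpha$ for each $\alpha<1$, locally uniformly in $x$. If $B_{s/2}(z)\subset B_s(x)$, averaging over the smaller ball shows that $|(c_{x,s}-c_{z,s/2})A_{z,s/2}|\le Cs^\alpha$. By \eqref{eq:growth}, $|c_{x,s}-c_{z,s/2}|\le Cs^{\alpha-\beta}$. Hence $c(x)=\lim_{s\to0}c_{x,s}$ exists and is H\"older continuous with every exponent below $1$. At Lebesgue points we have $\partial f=c\,\partial u$. Thus $\partial(f\circ u^{-1})=c\circ u^{-1}$, which has the same H\"older regularity.

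Any other harmonic chart is therefore locally of the form $\Psi\circ u$ with $\Psi\in C^{1,\alpha}$ for all $\alpha<1$, and $\Psi^{-1}\in C^{0,3/4}$. If $\partial\Psi(y)\xi=0$ with $\xi\neq0$, then $|\Psi(y+t\xi)-\Psi(y)|\le Ct^{3/2}$, so $t\le Ct^{9/8}$ for small $t$, which is absurd. So $\Psi$ is a $C^{1,\alpha}$-diffeomorphism, and (ii) follows.
\end{proof}

\begin{Lemma}\label{lem:core}
Suppose that the Ricci tensor is defined in the harmonic chart $u$. Let $f$ be as in Proposition \ref{prop:charts} (ii), $F=f\circ u^{-1}$ and $F_s=F*\rho_s$. Then $F_s\to F$ in $C^1_\loc$ and $\Delta F_s\to\Delta f$ in $L^2_\loc(\m)$.
\end{Lemma}
\begin{proof}
Put $a^{ij}=\mu g^{ij}$. We have $\partial_i(a^{ij}\partial_jF)=\mu\Delta f$ and $\partial_ia^{ij}=0$. Therefore
\[
\big(\mu\Delta F_s-(\mu\Delta f)*\rho_s\big)(y)=\int\partial_i\rho_s(y-z)\big(a^{ij}(y)-a^{ij}(z)\big)\big(\partial_jF(z)-\partial_jF(y)\big)dz.
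\]
By \eqref{eq:sob}, $a-a(\cdot-z)$ is locally $O(|z|)$ in $L^1$ and bounded in $L^9$, hence $O(|z|^{1/4})$ in $L^3$. The right-hand side is thus $O(s^{\alpha-3/4})$ in $L^3_\loc$, and we may take $\alpha>\frac34$. Since $\mu^{-1}\in\Li$, the claim follows.
\end{proof}

We turn to coframes. The next result replaces the pointwise bounds for regularised metrics that are available when $g\in C^1$ (\cite{KOV}). An index $k$ on an operator refers to $(g_k,V_k)$.

\begin{Proposition}\label{prop:approx}
Let $\Ric_N\ge K$ in an admissible coframe $\theta$. Suppose that $g$ is continuous or that $\theta$ is accretive. Then there are smooth $(g_k,V_k)$ with $C^{-1}h\le g_k\le Ch$ and $|V_k|\le C$, converging in measure to $(g,V)$, and positive numbers $q_k\to\infty$, $\eps_k\to0$, such that the following holds for all smooth vector fields $X$.
\begin{itemize}
\item[(i)] $\cR_k(X,X)\ge-C\|X\|_2^2-\eps_k\big(\|X\|_{q_k}^2+q_k^{-1}\|\nabla^kX\|_2^2\big)$.
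\item[(ii)] There is $\hat X\in\cW$ with $\|\hat X-X\|_2\le\eps_k\|X\|_\infty$ and
\[
\|\nabla\hat X\|_2+\|\dv\hat X\|_2\le C\big(\|\nabla^kX\|_2+\|\dv_kX\|_2\big)+\eps_k\|X\|_\infty.
\]
\end{itemize}
\end{Proposition}
\begin{proof}
\emph{Choice of levels.} Let $p=\frac{2n}{n+1}$ and $w=(\mathcal M|\varpi|^p)^{1/p}\in L^2$, where $\mathcal M$ is the maximal operator. The function $\lambda\mapsto\int_{\{w>\lambda\}}w$ is integrable at infinity, while $1/(\lambda\log\lambda)$ is not. So there is a sequence $\lambda=\lambda_k\to\infty$ such that, with $q=\log\lambda$, $G=\{w\le\lambda\}$ and $Z=M\setminus G$,
\begin{equation}\label{eq:levels}
q\lambda^2|Z|\le q\lambda\int_Zw\to0.
\end{equation}
The set $G$ is closed, and $|\varpi|\le w$ a.e.

\emph{Smoothing at a variable scale.} Let $\varrho$ be a regularised distance from $G$ (\cite[Ch.\ VI, \S2]{Ste70}). Fix a smooth non-decreasing $\beta$ with $\beta=1$ on $[0,\frac12]$ and $\beta(t)=t$ for $t\ge2$. For small $s>0$ put $r=s\beta(\varrho/s)$. Then $r$ is smooth and positive, $r=s$ near $G$, $\dist(\cdot,G)\le Cr$ and $|\partial^jr|\le C_jr^{1-j}$.

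Let $\eta,\kappa>0$ be small constants and $\Omega=\{r<\kappa/\lambda\}$. In each of finitely many trivialising charts, put $\Phi_z(x)=x+\eta r(x)z$ and replace the forms $\alpha=\theta^a,V$ by $\int\Phi_z^*\alpha\,\rho(z)\,dz$. Gluing with a fixed partition of unity gives smooth $\theta_r,V_r$ on $\Omega$, whose derivatives of order $j\ge0$ are $O(r^{-j})$. Let $\varpi_r=(1,d^D\theta_r,dV_r)$. For $x\in\Omega$, all points $\Phi_z(x)$ lie in a ball $B$ of radius $Cr(x)$ centred in $G$, so $(\fint_B|\varpi|^p)^{1/p}\le C\lambda$. Since $d$ commutes with $\Phi_z^*$,
\begin{equation}\label{eq:bdd}
|\varpi_r|\le C\lambda\quad\text{on }\Omega.
\end{equation}

We claim that $\theta_r$ is uniformly invertible. Up to an error $O(\eta+r)$, $\theta_r(x)$ is an average of $\theta$ over $B$ with density at most $C_\eta/|B|$. In the accretive case it is therefore enough to take $\eta$ small. If $g$ is continuous, choose coordinates in which $g=I$ at the centre of $B$ and $\det\theta>0$. Then $\dist(\theta,SO(n))\to0$ uniformly on $B$ as $\lambda\to\infty$. By \eqref{eq:IL} and Sobolev's inequality, $\theta=dF+\theta'$ with $(\fint_B|\theta'|^2)^{1/2}\le Cr\lambda\le C\kappa$. The rigidity estimate of \cite{FJM02} provides $R\in SO(n)$ with $\|dF-R\|_{L^2(B)}\le C\|\dist(dF,SO(n))\|_{L^2(B)}$. Hence $\theta_r(x)$ is close to $R$ if we choose first $\eta$ and then $\kappa$ small, and $\lambda$ large. This proves the claim. From now on $\eta$ and $\kappa$ are fixed.

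On $G$ our construction is ordinary mollification at scale $\eta s$. We may thus choose $s\le\kappa/(100\lambda)$ such that
\begin{equation}\label{eq:good}
\int_G\big(|\theta_r-\theta|+|V_r-V|+|\varpi_r-\varpi|\big)\le\lambda^{-4}.
\end{equation}
Fix a smooth $\chi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$. Put
\[
\chi=\chi_0(\lambda r/\kappa),\quad\psi=\chi_0(4\lambda r/\kappa),\quad g_k=\chi\la\theta_r\cdot,\theta_r\cdot\ra+(1-\chi)h,\quad V_k=\chi V_r.
\]
Then $\chi=1$ near the support of $\psi$, and $\psi=1$ near $G$. By \eqref{eq:levels}--\eqref{eq:good}, $(g_k,V_k)\to(g,V)$ in measure and
\begin{equation}\label{eq:L2}
\|\varpi_r-\varpi\|_{L^2(\Omega)}+\|d\psi\|_2\to0.
\end{equation}

\emph{Proof of (ii).} Put $\sigma=\psi\theta_rX$ and $\hat X=\theta^{-1}\sigma$. The first estimate follows from \eqref{eq:good} and $|Z|\to0$. If $\omega_r$ is the connection form of $\theta_r$, then
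\[
\theta\nabla\hat X=\theta_r\nabla^k(\psi X)+(\omega-\omega_r)\sigma,\qquad
\hat XV=\psi\,XV_k+(dV\circ\theta^{-1}-dV_r\circ\theta_r^{-1})\sigma.
\]
The two differences tend to $0$ in $L^2(\Omega)$, by \eqref{eq:L2} and dominated convergence. As $\dv\hat X=\tr\nabla\hat X-\hat XV$ and $XV_k=\tr\nabla^kX-\dv_kX$, the second estimate follows.

\emph{Proof of (i).} By homogeneity it suffices to show that $\cR_k(X,X)\ge-C\|X\|_2^2-o(1)$, uniformly over all $X$ with $\|X\|_q\le1$ and $\|\nabla^kX\|_2^2\le q$. Since $q=\log\lambda$, the inequalities of Chebyshev and H\"older give
\begin{equation}\label{eq:almost}
|\{|X|>e^3\}|\le\lambda^{-3},\qquad\int_S|X|^2\le C(|S|+\lambda^{-3})\quad\text{for every measurable }S.
\end{equation}
The set $\{\psi\ne1\}$ lies in $Z$. On it $r\ge\kappa/(16\lambda)$, so $\Ric_{g_k}+\nabla^2V_k=O(\lambda^2)$. Hence
\[
\cR_k(X,X)=\cR_k(\psi X,\psi X)+O(\lambda^2|Z|+\lambda^{-1})=\int I(\theta_r,V_r,\sigma)+o(1).
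\]
We have $|D\sigma|\le C|\nabla^kX|+C(|\varpi_r|1_\Omega+|d\psi|)|X|$. The coefficient of $|X|$ is $O(\lambda)$ and bounded in $L^2$. Splitting at $|X|=e^3$ and using \eqref{eq:almost}, we get $\|D\sigma\|_2^2\le Cq$.

Fix $\nu\in(0,1)$ and put $t=q\lambda/\nu$. Embed $E$ in a trivial bundle and cut off the components of $\sigma$ at a fixed height. Then apply the Lipschitz truncation of \cite{AF84}, which makes a $W^{1,2}$-function $f$ $Ct$-Lipschitz by changing it on a set of measure at most $Ct^{-2}\|f\|_{W^{1,2}}^2$. Cutting off again and projecting to $E$, we obtain a section $\tilde\sigma$ with
\[
|\tilde\sigma|\le C,\qquad|D\tilde\sigma|\le Ct,\qquad\tilde\sigma=\sigma\text{ outside a set }S\text{ with }|S|\le C(qt^{-2}+\lambda^{-3}).
\]
Here and below $C$ is independent of $\nu$. The curvature assumption gives
\[
\int I(\theta,V,\tilde\sigma)\ge K\int|\tilde\sigma|^2d\m\ge-C\|X\|_2^2-o(1).
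\]
It remains to compare the two integrals. On $G\setminus S$ we have $\sigma=\tilde\sigma$ and $D\sigma=D\tilde\sigma$ a.e. By \eqref{eq:I}, \eqref{eq:bdd} and \eqref{eq:good}, the integrals over this set differ by at most $C\lambda t\cdot\lambda^{-4}=o(1)$. Let $m=|S|+|Z|+\lambda^{-3}$, so that $q\lambda^2m\le C\nu^2+o(1)$ by \eqref{eq:levels}. Then
\begin{align*}
\int_{S\cup Z}|I(\theta_r,V_r,\sigma)|&\le C\int_{S\cup Z}\big(\lambda|\sigma||D\sigma|+\lambda^2|\sigma|^2\big)\le C\lambda\sqrt{qm}+C\lambda^2m\le C\nu+o(1),\\
\int_{S\cup Z}|I(\theta,V,\tilde\sigma)|&\le Ct\lambda|S|+Ct\int_Zw+C\int_{S\cup Z}|\varpi|^2\le C\nu+o(1).
\end{align*}
In the last step we used \eqref{eq:levels} once more. Since $\nu$ is arbitrary, (i) follows.
\end{proof}

\section{From distributional to synthetic lower Ricci bounds}\label{sec:d2s}

\begin{Theorem}\label{th:harm}
Let $g$ and $V$ be continuous. If $M$ is covered by harmonic charts in which $\Ric_N\ge K$, then $(M,d_g,\m)$ satisfies $\CD(K,N)$.
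\end{Theorem}
\begin{proof}
Let $F$ be smooth in one of the charts, and denote its partial derivatives by lower indices. By \eqref{eq:sob}, the following identities hold in $\mathcal D'$:
\begin{align*}
\tfrac12\partial_k\big(\mu g^{kl}\partial_l|\nabla F|^2\big)&=\tfrac12F_iF_j\,\partial_k(\mu g^{kl}\partial_lg^{ij})+2\mu g^{kl}\partial_kg^{ij}F_{il}F_j+\mu g^{ij}g^{kl}(F_{ikl}F_j+F_{ik}F_{jl}),\\
\mu\la\nabla F,\nabla\Delta F\ra&=\mu g^{jk}\partial_kg^{il}F_{il}F_j+\mu g^{ij}g^{kl}F_{ikl}F_j.
\end{align*}
By \eqref{eq:koszul}, their difference is $F_iF_j\bRic^{ij}+\mu|\nabla^2F|^2$, where $\nabla^2F=F_{kl}\,dy^k\otimes dy^l+F_iH^i$. The inequality of Definition \ref{def:harm} remains valid for $\xi_i=F_i$, as one sees by mollifying the non-negative matrix of distributions involved. Note that $F_i\tr H^i=\tr\nabla^2F-\Delta F$. Testing with a smooth, compactly supported $\Phi\ge0$ and using \eqref{eq:elem}, we obtain
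\begin{equation}\label{eq:bochner}
\int\Big(\tfrac12|\nabla F|^2\Delta\Phi+\Delta F\big(\Phi\Delta F+\la\nabla F,\nabla\Phi\ra\big)\Big)d\m\ge\int\Phi\Big(K|\nabla F|^2+\frac{(\Delta F)^2}{N}\Big)d\m.
\end{equation}

Let $\mathcal A=\{f\in\Dom(\Delta):\Delta f\in\Li\}$. By Lemma \ref{lem:core}, \eqref{eq:bochner} extends to all $F,\Phi\in\mathcal A$ such that $\Phi\ge0$ has compact support in the chart. By Proposition \ref{prop:charts}, elements of $\mathcal A$ are continuous with gradient in $\Li$, so smooth functions of finitely many of them lie in $\mathcal A$. Also, $\mathcal A$ contains the test functions of each harmonic chart. It thus contains a partition of unity subordinate to our charts, and \eqref{eq:bochner} holds for all $F\in\mathcal A$ and $0\le\Phi\in\mathcal A$. The functions $v$ in \eqref{eq:res} and $\phi$ in \eqref{eq:BE} belong to $\mathcal A$. One integration by parts gives \eqref{eq:BE}, and Proposition \ref{prop:BE} applies.
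\end{proof}

\begin{Theorem}\label{th:frame}
Let $\Ric_N\ge K$ in an admissible coframe $\theta$. If $g$ is continuous or $\theta$ is accretive, then the synthetic bound holds.
\end{Theorem}
\begin{proof}
Let $f$, $b$ and $v$ be as in \eqref{eq:res}. We show that $\nabla v\in\cW$. Constants may depend on $f$.

\emph{A nonlinear approximation.} Take $(g_k,V_k)$ from Proposition \ref{prop:approx}, and put $\delta=1/q_k$ and $L=\eps_k^{-1/2}$. In this step all operations refer to $(g_k,V_k)$. Let $v_k$ minimise
\[
\int\Big(\frac{L^2}{1+\delta}\Big(1+\frac{|\nabla v_k|^2}{L^2}\Big)^{\frac{1+\delta}{2}}+\frac b2v_k^2-fv_k\Big)d\m_k.
\]
Truncation shows that $b|v_k|\le\|f\|_\infty$. The minimiser is of class $C^{1,\alpha}$ by \cite{Tol84}, hence smooth by Schauder theory. With $t=|\nabla v_k|$ it satisfies
\[
bv_k-\dv X_k=f,\qquad X_k:=(1+t^2/L^2)^{\frac{\delta-1}{2}}\nabla v_k.
\]
So $|\dv X_k|\le C$, and testing with $v_k$ gives $\int t|X_k|\le C$. Directly from the definition,
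\[
\frac{\min(t,L)}{\sqrt2}\le|X_k|\le t,\qquad|X_k|\le L(1+t/L)^\delta,\qquad|X_k-\nabla v_k|\le\frac{t\min(t,L)}{L}.
\]
It follows that
\begin{equation}\label{eq:Xk}
\|t\|_1+\|X_k\|_2\le C,\qquad\|X_k\|_{q_k}\le CL,\qquad\|X_k-\nabla v_k\|_1\le C/L.
\end{equation}

Up to a positive factor, $\nabla X_k=S\circ\nabla^2v_k$, where $S$ is symmetric with eigenvalues $1$ and $\gamma=\frac{L^2+\delta t^2}{L^2+t^2}\in[\delta,1]$. In an eigenbasis of $S$, a symmetric matrix $H$ satisfies
\[
\tr(SHSH)=\sum s_is_jH_{ij}^2\ge\gamma\sum s_i^2H_{ij}^2=\gamma|SH|^2.
\]
With Proposition \ref{prop:approx} (i) and \eqref{eq:Xk} we deduce that
\[
\int\gamma|\nabla X_k|^2d\m_k\le\int(\dv X_k)^2d\m_k-\cR_k(X_k,X_k)\le C+C\eps_k\big(L^2+\delta\|\nabla X_k\|_2^2\big).
\]
For large $k$ the last term can be absorbed, since $\gamma\ge\delta$. Thus $\int\gamma|\nabla X_k|^2\le C$.

Put $Y_k=\chi_0(|X_k|/L)X_k$. On its support $t\le L$, so $\gamma\ge\frac12$. Hence $\|\nabla Y_k\|_2+\|\dv Y_k\|_2\le C$. Moreover, $\|Y_k\|_\infty\le CL$ and $\|Y_k-X_k\|_1\le C/L$.

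\emph{Passage to the limit.} By \eqref{eq:Xk}, a subsequence satisfies $v_k\to\bar v$ in $L^1$ and $X_k\rightharpoonup X$ in $L^2$, with $X=\nabla\bar v$. The equation passes to the limit, so $\bar v=v$. By Proposition \ref{prop:approx} (ii), the fields $\hat Y_k\in\cW$ converge weakly to $X=\nabla v$, and $\nabla\hat Y_k$ and $\dv\hat Y_k$ are bounded in $L^2$. Mazur's lemma yields $W_j\in\cW$ such that
\[
W_j\to X,\qquad\dv W_j\to\Delta v,\qquad\nabla W_j\to T\qquad\text{in }L^2.
\]
Since $dW_j^\flat\to d(dv)=0$ in distributions, $T$ is symmetric by \eqref{eq:LC}.

\emph{The gradient is bounded.} Let $\Lambda>\|\nabla f\|_\infty$, where the norm is taken with respect to $g$. Put $\phi_j=(1-\Lambda/|W_j|)_+$ and $\phi_\infty=(1-\Lambda/|X|)_+$. Then $\nabla(\phi_jW_j)$ and $\dv(\phi_jW_j)$ are bounded in $L^2$. Also $\la\nabla W_j,\nabla(\phi_jW_j)\ra\ge0$, because $\phi_j$ is a non-decreasing function of $|W_j|$. As the antisymmetric part of $\nabla W_j$ tends to zero in $L^2$, \eqref{eq:loc} gives
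\[
K\int\phi_j|W_j|^2d\m\le\cR(W_j,\phi_jW_j)\le\int\Delta v\,\dv(\phi_jW_j)\,d\m+o(1).
\]
Integrate by parts, insert $\Delta v=bv-f$ and let $j\to\infty$. The result is
\[
(K+b)\int\phi_\infty|X|^2d\m\le\int\phi_\infty|X||\nabla f|\,d\m.
\]
Since $K+b\ge1$, this forces $|X|\le\Lambda$. Now $D(\theta X)=\theta T-\omega\,\theta X$ holds in $L^1$ by passing to the limit, and the right-hand side lies in $L^2$. So $X\in\cW$, and $\nabla X=T$ is symmetric.

\emph{Conclusion.} Let $\phi$ be as in \eqref{eq:BE}. By \eqref{eq:Rphi} and the symmetry of $\nabla X$,
\[
\cR(X,\phi X)=\frac12\int|\nabla v|^2\Delta\phi\,d\m-\int\phi\big(\la\nabla v,\nabla\Delta v\ra+|\nabla X|^2\big)d\m.
\]
Thus \eqref{eq:loc} and \eqref{eq:elem} imply \eqref{eq:BE}, and Proposition \ref{prop:BE} finishes the proof.
\end{proof}

\section{From synthetic to distributional lower Ricci bounds}\label{sec:s2d}

In this direction no condition on the coframe is needed beyond admissibility.

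\begin{Theorem}\label{th:converse}
Assume the synthetic bound.
\begin{itemize}
\item[(i)] If $g$ and $V$ are continuous, then $\Ric_N\ge K$ in every harmonic chart.
\item[(ii)] If $V\in W^{1,2}\cap L^\infty$, then $\Ric_N\ge K$ in every admissible coframe.
\end{itemize}
\end{Theorem}
\begin{proof}
(i) By the remark after Theorem \ref{th:gigli}, each $\nabla u^k$ locally agrees with an element of $\cH$. By \eqref{eq:LC}, its covariant derivative is a symmetric tensor in $L^2_\loc(\m)$, and $g^{ij}\in W^{1,q}_\loc$ for all $q<2$. The latter holds in smooth charts, and hence in the harmonic chart. Inserting the first identity of \eqref{eq:LC} into \eqref{eq:koszul} shows that this covariant derivative is $H^k$. So the Ricci tensor is defined. For $X=\xi_i\nabla u^i$, \eqref{eq:loc} reads
\[
-\int\Big(\tfrac12\la\nabla|X|^2,\nabla\phi\ra+\phi\,|\xi_iH^i|^2\Big)d\m\ge\int\phi\Big(K|X|^2+\frac{(\xi_i\tr H^i)^2}{N-n}\Big)d\m
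\]
for all Lipschitz $\phi\ge0$ with compact support in the chart. By mollification in smooth charts this extends to compactly supported $\phi\ge0$ in $W^{1,2n}$. These include the non-negative test functions of the harmonic chart.

(ii) We first show that $\cW\subset\cH$. Let $X\in\cW$, so that $dX^\flat,\dv X\in L^2$. Cover $M$ by coordinate balls $B_j$ of radius $r$ with bounded overlap. Choose a subordinate partition of unity with $|d\phi_j|\le C/r$. On $B_j$ write $X^\flat=dF_j+\alpha_j$ as in \eqref{eq:IL}, and let $v_j$ be harmonic with $z_j:=F_j-v_j\in W^{1,2}_0(B_j)$. Then
\[
\int|\nabla z_j|^2d\m=\int\la dF_j,dz_j\ra\,d\m=-\int\big(z_j\dv X+\la\alpha_j,dz_j\ra\big)d\m.
\]
By Poincar\'e's inequality,
\[
\|X-\nabla v_j\|_{L^2(B_j)}\le Cr\big(\|dX^\flat\|_{L^2(B_j)}+\|\dv X\|_{L^2(B_j)}\big).
\]
The fields $X_r=\sum\phi_j\nabla v_j\in\cH$ therefore converge to $X$ in $L^2$. Since $\sum d\phi_j=0$,
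\[
dX_r^\flat=\sum d\phi_j\wedge(dv_j-X^\flat),\qquad\dv X_r=\sum\la\nabla\phi_j,\nabla v_j-X\ra,
\]
and both are bounded in $L^2$. By weak compactness, $X\in\cH$.

We now have two covariant derivatives $\nabla,\nabla'$ on $\cW$, and both satisfy \eqref{eq:LC}. Consequently $\la(\nabla-\nabla')_{e_c}e_a,e_b\ra$ is antisymmetric in $a,b$ and symmetric in $b,c$, so it vanishes. The first identity of \eqref{eq:LC} then gives $\nabla=\nabla'$ on $\cW$. Now \eqref{eq:loc} follows from Theorem \ref{th:gigli}.
\end{proof}

Theorems \ref{th:harm}, \ref{th:frame} and \ref{th:converse}, together with Remark \ref{rem:GT}, give our main result.

\begin{Theorem}\label{th:main}
Let $M$ be a closed connected manifold of dimension $n\ge2$, $K\in\R$ and $N\in[n,\infty]$.
\begin{itemize}
\item[(i)] Let $g$ and $V$ be continuous. Then $(M,d_g,e^{-V}\vol_g)$ satisfies $\CD(K,N)$ if and only if $\Ric_N\ge K$ in the charts of one, and hence of every, harmonic atlas.
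\item[(ii)] Let $V\in W^{1,2}\cap L^\infty$, and let $\theta$ be an admissible coframe of a bounded metric $g$. Suppose that $g$ is continuous or that $\theta$ is accretive. Then the synthetic bound holds if and only if $\Ric_N\ge K$ in $\theta$. In particular, this applies to every bounded metric in $W^{1,2}$, with the usual distributional Ricci tensor.
\end{itemize}
\end{Theorem}

Thus for continuous data all the distributional bounds considered here agree whenever they apply. Since Definition \ref{def:harm} does not involve $N$ when $V$ is constant, we also see that $\CD(K,\infty)$ and $\CD(K,n)$ are equivalent for every continuous metric with its volume measure.

The next example shows that part (i) is not contained in part (ii), nor in any result for $W^{1,2}$-metrics.

\begin{Example}\label{ex:convex}
Take a closed convex surface of revolution which is smooth except at one pole, where it is a radial graph of slope $(\log\frac1r)^{-1/8}$. Its metric is continuous. It satisfies $\CD(0,2)$, being a limit of smooth convex surfaces. Suppose that it had an admissible coframe. Away from the pole, in isothermal coordinates, this differs from a smooth coframe by a unimodular complex factor $z$ with $\bar\partial z\in L^2_\loc$. So $z\in W^{1,2}_\loc$, and the connection forms differ by a multiple of the closed form $\bar z\,dz$. Hence the curvature form $K_g\,d\vol_g$ is the exterior derivative of an $L^2$-form on a punctured disc, and $|\int\phi K_g\,d\vol_g|\le C\|d\phi\|_2$ for Lipschitz $\phi$ with compact support there. Let $\phi$ be piecewise linear in $\log\frac1r$, equal to $1$ on $[T,2T]$ and to $0$ outside $[T/2,3T]$. The left-hand side is at least $cT^{-1/4}$, while $\|d\phi\|_2\le CT^{-1/2}$. This is impossible for large $T$. Since the argument is invariant under bi-Lipschitz changes of coordinates, the metric is not of class $W^{1,2}$ in any of them.
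\end{Example}

The hypothesis on $g$ or $\theta$ in part (ii) cannot be omitted. Branched covers are a known source of singular coframes (cf.\ \cite{HS02}), and they separate the two theories.

\begin{Example}\label{ex:branch}
Let $F:\Sigma\to T^2$ be a double cover of a flat torus, branched at two points. Give $\Sigma$ the smooth structure in which $F$ is a local diffeomorphism elsewhere and equals $(r,\varphi)\mapsto(r,2\varphi)$ near these points. On $M=\Sigma\times T^{n-2}$, $\theta=d(F\times\mathrm{id})$ is an admissible coframe with values in the trivial bundle. Its metric is bounded and lies in $W^{1,p}$ for all $p<2$. Take $V=0$. Since $d\theta=0$, the computation proving \eqref{eq:I} gives $\cR\equiv0$. So the distributional Ricci tensor vanishes.

Near a branch point, however, $\Sigma$ is a cone of angle $4\pi$. Consider two discs of radius $\eps$ whose centres lie at the same small, fixed distance from the tip and are separated by the angle $2\pi$. All minimising geodesics between them pass through the tip. Their midpoints lie in two sectors of radius $\eps$ and angle $O(\eps)$, whose area is $O(\eps^3)$. Apply $\CD(K,\infty)$ to the uniform measures on the products of these discs with $T^{n-2}$. This gives $3\log\frac1\eps\le2\log\frac1\eps+C$, which is false for small $\eps$. So $\CD(K,\infty)$ fails for every $K$.
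\end{Example}

We end with two questions which our results leave open. We have treated closed manifolds only, as in \cite{KOV}. The proof of Theorem \ref{th:frame} uses an integrated inequality that we do not know how to localise, so the non-compact case of \cite{MR} is not recovered. Secondly, for $C^1$-metrics the distributional bound is equivalent to uniform approximability by smooth metrics with $\Ric\ge K-\eps$ (\cite{KOV}). We do not know whether every continuous metric satisfying $\CD(K,\infty)$ admits such approximations.

\end{document}
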